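# Isomonodromy transformations and Krall's problem for orthogonal polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all sequences of orthogonal polynomials that are eigenfunctions of a differential operator of arbitrary order. This solves the problem posed by H. L. Krall in 1938 and, for positive measures, proves the conjecture of Magnus. We also solve the corresponding problem for difference operators. For $q$-difference operators we show that every solution is a rational transform of a $q$-classical one. The proofs apply elementary isomonodromy transformations to two linear difference systems, the Pearson equation and the three-term recurrence.

## Introduction

Bochner [Bo] showed in 1929 that the only orthogonal polynomials which are eigenfunctions of a second order differential operator are the classical ones. In 1938 H. L. Krall [Kr1] asked what happens for operators of any order. He proved that the order is even, and he settled order four [Kr2].

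Many examples have been found since. They are obtained from Laguerre and Jacobi weights by adding point masses, or derivatives of point masses, at the endpoints; see [Ko], [KK], [Z], [GHH], [GY]. Magnus conjectured that the only positive measures which occur are classical weights with masses at the endpoints, see [EKLW]. The converse results known to us assume something about the order or the measure. Classical weights with added masses are studied in [KYL], and compactly supported measures in [KL], [BRS]. For the history we refer to [EKLW], [HST].

The question for difference operators goes back to Askey. Here added masses lead to operators of infinite order [BH], [BK]. The first examples of finite order greater than two are due to Durán [D1], and further families were constructed in [DI], [D2]. As far as we know, none of these lists has been proved complete.

In this paper we solve both classification problems, with no assumption on the order, the support or positivity.

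Let $u$ be a linear functional on $\mathbb C[x]$. Assume that it is *quasi-definite*: there are monic polynomials $P_n$ of degree $n=0,1,\dots$ with $\langle u,P_mP_n\rangle=h_n\delta_{mn}$ and $h_n\ne0$. We ask when a nonscalar operator $L$ satisfies
$$LP_n=\lambda_nP_n,\qquad n=0,1,\dots \tag{1}$$
Functionals are considered up to constant factors and complex affine changes of $x$.

Denote by $u^{\alpha}$ and $u^{\alpha,\beta}$ the functionals given by $x^\alpha e^{-x}$ on $(0,\infty)$ and by $(1-x)^\alpha(1+x)^\beta$ on $(-1,1)$, continued analytically to all $\alpha,\beta\notin\{-1,-2,\dots\}$. Let $\nu_c$ stand for a finite linear combination of $\delta_c,\delta_c',\dots$.

Our first result (Theorem 5.1) says that (1) holds for a differential operator exactly when $u$ is one of the following:

- **(H)** the Hermite functional;
- **(B)** a Bessel functional, that is, $\langle u,x^2p'+(\alpha x+2)p\rangle=0$ for all polynomials $p$;
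- **(L)** $u^\alpha+\nu_0$, where $\nu_0=0$ unless $\alpha\in\mathbb Z_{\ge0}$;
- **(J)** $u^{\alpha,\beta}+\nu_1+\nu_{-1}$, where $\nu_1=0$ unless $\alpha\in\mathbb Z_{\ge0}$, and $\nu_{-1}=0$ unless $\beta\in\mathbb Z_{\ge0}$.

The existence of $L$ in these cases is essentially known from the papers cited above, and we include a short proof. The new statement is that there are no other cases.

For difference operators, call a functional $u_0$ *classical* if it is not finitely supported and
$$\langle u_0,\varphi^+(x)p(x+1)\rangle=\langle u_0,\varphi^-(x-1)p(x)\rangle\quad\text{for all }p, \tag{2}$$
where $\varphi^\pm$ are nonzero polynomials with $\deg\varphi^\pm\le2$ and $\deg(\varphi^+-\varphi^-)\le1$. These are the Pearson equations of the Charlier, Meixner and Hahn families with complex parameters.

Our second result (Theorem 3.1) says that (1) holds for a difference operator exactly when $u$ is a *rearrangement* of a classical functional. Rearrangements are defined and constructed in §2. For example, those of Charlier type are
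$$\sum_{k\ge0}\ \prod_{f\in F}(k-f)\,\frac{a^k}{k!}\,\delta_k,\qquad F\subset\mathbb Z_{\ge0}\ \text{finite}.$$
So Durán's list of Krall–Charlier measures is complete.

For $q$-difference operators we prove a necessary condition only (Theorem 3.4). Quadratic lattices and finite families of polynomials are not treated.

The method comes from Borodin's isomonodromy theory [B] of systems $Y(z+1)=A(z)Y(z)$. There a rational multiplier acts by $A(z)\mapsto R(z+1)A(z)R(z)^{-1}$ and carries the left and right solutions along. It is built from elementary multipliers, each attached to one point and one vector, which move the zeros of $\det A$ by integers.

For a difference operator $L$ we apply such multipliers to the Pearson equation of $u$, and compare the zeros that cannot be cancelled with the degrees of the coefficients of $L$. For a differential operator the relevant system is the three-term recurrence, whose coefficients are rational in $n$. The variable $x$ is then a deformation parameter, and elementary multipliers remove the superfluous poles of the deformation equation.

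## 1. Krall's symmetry equations

The material of this section is standard, cf. [Kr1], [EKLW], [D1].

Let $\mathcal L=\mathbb C((x^{-1}))$, and let $\operatorname{res}$ be the coefficient of $x^{-1}$. A series $F\in\mathcal L$ is a polynomial if and only if $\operatorname{res}(pF)=0$ for all polynomials $p$. The *Stieltjes series* of $u$ is
$$S=\sum_{k\ge0}\langle u,x^k\rangle x^{-k-1},\qquad\text{so that}\qquad \langle u,p\rangle=\operatorname{res}(pS).$$
It is rational if and only if $u$ is annihilated by a nonzero polynomial, and we then call $u$ *finitely supported*. A quasi-definite functional is not finitely supported.

Let $\partial=d/dx$ and $Tp(x)=p(x+1)$. We write $L^*$ for the transpose of $L$ with respect to the pairing $\operatorname{res}(FG)$. Thus $\partial^*=-\partial$ and $T^*=T^{-1}$. We call $L$ *symmetric for $u$* if $\langle u,fLp\rangle=\langle u,pLf\rangle$ for all polynomials $f,p$. This is equivalent to
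$$L^*(Sp)-S\,Lp\in\mathbb C[x]\quad\text{for all }p\in\mathbb C[x]. \tag{1.1}$$

**Proposition 1.1.** *Relation (1) holds if and only if $L$ maps $\mathbb C[x]$ to itself without raising degrees and is symmetric for $u$.*

*Proof.* An operator that is diagonal in the basis $P_n$ has both properties. Conversely, they imply that $LP_n$ has degree at most $n$ and is orthogonal to all polynomials of degree less than $n$. ∎

**Proposition 1.2.** *Let $L=\sum_{j=0}^N\ell_j\partial^j$, with $N\ge1$ and $\ell_N\neq0$, satisfy (1). Then $\ell_j$ is a polynomial of degree at most $j$, $N$ is even, and*
$$N(\ell_NS)'-2\ell_{N-1}S\in\mathbb C[x]. \tag{1.2}$$
*The eigenvalue $\lambda_n$ is a nonconstant polynomial in $n$. For each $k$, the coefficient $p_k(n)$ of $x^{n-k}$ in $P_n$ is a rational function of $n$ for large $n$.*

*Proof.* The first claim follows by applying $L$ to $1,x,x^2,\dots$. Write the left side of (1.1) as $\sum_j(\mathcal D_jS)\,p^{(j)}$, where the $\mathcal D_j$ are differential operators with polynomial coefficients. Taking $p=1,x,\dots$ gives
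$$\mathcal D_jS\in\mathbb C[x]\quad\text{for all }j. \tag{1.3}$$
Since $\mathcal D_NS=((-1)^N-1)\ell_NS$, the order $N$ is even. The case $j=N-1$ is (1.2).

Next, $Lx^n=\sum_ic_i(n)x^{n-i}$ with polynomials $c_i$. Here $c_0(n)=\lambda_n$ is not constant, because $L$ is not scalar. The relations
$$(\lambda_n-\lambda_{n-k})\,p_k(n)=\sum_{i=1}^kc_i(n-k+i)\,p_{k-i}(n)$$
give the last claim by induction on $k$. ∎

**Proposition 1.3.** *Let $L=\sum_{j=-r}^r\ell_jT^j$ map $\mathbb C[x]$ to itself. Then the $\ell_j$ are polynomials, and $L$ is symmetric for $u$ if and only if*
$$\ell_{-j}(x+j)S(x+j)-\ell_j(x)S(x)\in\mathbb C[x],\qquad j=1,\dots,r. \tag{1.4}$$
*If $L$ does not raise degrees, then*
$$\deg\sum_jj^k\ell_j\le k\quad(k\ge0),\qquad \deg\ell_j\le2r. \tag{1.5}$$

*Proof.* We have $j^k=\sum_i\binom ki(-x)^{k-i}(x+j)^i$. So if $\sum_jF_j(x)p(x+j)$ is a polynomial for all $p$, then all sums $\sum_jj^kF_j$ are polynomials. Inverting the Vandermonde matrix with $0\le k\le2r$, we see that each $F_j$ is a polynomial.

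Applied to $L$, this argument gives the first claim and (1.5). Applied to (1.1), it gives (1.4), since the conditions for $j$ and $-j$ are equivalent. ∎

## 2. Isomonodromy transformations of the Pearson equation

Let $S\in\mathcal L\setminus\mathbb C(x)$ satisfy
$$S(x+1)=\rho(x)S(x)+\sigma(x),\qquad\rho,\sigma\in\mathbb C(x). \tag{2.1}$$
This is a triangular linear system for the vector $(S,1)^t$. Iterating it and clearing denominators, we get for each $j\ge1$
$$\varphi_j^-(x)S(x+j)=\varphi_j^+(x)S(x)+U_j(x), \tag{2.2}$$
where the polynomials $\varphi_j^\pm,U_j$ have no common zero. They are unique up to a common constant factor, because $S\notin\mathbb C(x)$. Put
$$\delta_j=\max(\deg\varphi_j^+,\deg\varphi_j^-).$$

A *multiplier* is a map $S\mapsto\tilde S=gS+h$ with $g,h\in\mathbb C(x)$ and $g\ne0$. It replaces $\rho$ by $\rho(x)g(x+1)/g(x)$. Hence it preserves the degree $\deg\rho$ (the order of growth at infinity) and the value $\rho(\infty)\in\mathbb C\cup\{\infty\}$.

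Triangular systems are not generic, so [B, Theorem 2.1] does not apply as stated. We construct the multipliers directly, by comparing left and right solutions near each class modulo $\mathbb Z$. Related local invariants appear in [H], [AB].

Let $\mathcal K=\mathbb C((\varepsilon))$ and $\mathcal O=\mathbb C[[\varepsilon]]$. A *disc* is a subset $a+\varepsilon^k\mathcal O$ of $\mathcal K$. Joining each disc to the next larger one, we obtain a tree, the Bruhat–Tits tree. Invertible affine maps of $\mathcal K$ act on it by isometries.

For a class $C\in\mathbb C/\mathbb Z$, the solutions $s:C\to\mathcal K$ of
$$s(y+1)=\rho(y+\varepsilon)s(y)+\sigma(y+\varepsilon)$$
form an affine line over $\mathcal K$. For $y\in C$, let $v(y)$ be the disc in this line that consists of the solutions with $s(y)\in\mathcal O$.

**Lemma 2.1.** $\operatorname{dist}(v(y),v(y+j))=\operatorname{ord}_y(\varphi_j^+\varphi_j^-)$.

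*Proof.* Evaluate the polynomials in (2.2) at $y+\varepsilon$. In the coordinate $s(y+j)$, the two discs are $(\varphi_j^+\mathcal O+U_j)/\varphi_j^-$ and $\mathcal O$. One of $\varphi_j^\pm,U_j$ is a unit, so the smallest disc containing both is $\mathcal O/\varphi_j^-$. Its distances from them are $\operatorname{ord}_y\varphi_j^+$ and $\operatorname{ord}_y\varphi_j^-$. ∎

Thus $v$ is constant on all but finitely many classes. On every class $C$ it equals a fixed disc $v_C^l$ far to the left and a fixed disc $v^r_C$ far to the right. A multiplier identifies the solution lines of $S$ and $\tilde S$ by $\tilde s(y)=g(y+\varepsilon)s(y)+h(y+\varepsilon)$, so we may compare $v$ with $\tilde v$.

**Proposition 2.2.** *A multiplier changes $v$ at finitely many points only, and so preserves all $v^l_C$ and $v_C^r$. Every change of $v$ at finitely many points is produced by a multiplier. One can take $\tilde S=O(x^{-1})$, and $\tilde S$ is then unique up to a constant factor.*

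*Proof.* We have $\tilde v(y)=v(y)$ exactly when $g$, $1/g$ and $h$ are regular at $y$. This proves the first claim and the uniqueness. It also shows that the polynomial part of $\tilde S$ may be dropped.

Consider the elementary multipliers
$$S\mapsto(x-c)S,\qquad S\mapsto\frac{S-t}{x-c}\quad(t\in\mathbb C). \tag{2.3}$$
They change $v$ only at $c$. The first moves $v(c)$ to its larger neighbour. The others move it to each of its smaller neighbours. Since the tree is connected, their compositions produce any prescribed change. ∎

Call $S$ *minimal* if $v$ changes its value at most once along each class. By Proposition 2.2, a multiplier takes any $S$ to a minimal one. Denote by $[v^l_C,v^r_C]$ the geodesic segment in the tree, and put
$$D=\sum_C\operatorname{dist}(v^l_C,v^r_C),\qquad E=\frac{D+|\deg\rho|}2,\qquad \xi=\sum_C\sum_{y\in C}\operatorname{dist}\bigl(v(y),[v^l_C,v^r_C]\bigr).$$
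The numbers $D$ and $E$ are invariant under multipliers.

**Proposition 2.3.** *We have $\delta_j\ge Ej$ for all $j$, and $\delta_j=Ej+\xi$ for all large $j$. If $S$ is minimal, then $\delta_1=E$.*

*Proof.* Since $\deg\varphi_j^+-\deg\varphi_j^-=j\deg\rho$, Lemma 2.1 gives
$$2\delta_j=j|\deg\rho|+\sum_{y\in\mathbb C}\operatorname{dist}(v(y),v(y+j)).$$
The claim for minimal $S$ follows at once.

Each class $C$ splits into $j$ progressions of step $j$. Along each of them $v$ travels from $v^l_C$ to $v^r_C$, so the sum is at least $jD$. For large $j$, a progression has at most one point $y$ between the region where $v=v^l_C$ and the region where $v=v^r_C$. Passing through $v(y)$ lengthens the trip by twice the distance from $v(y)$ to the geodesic. ∎

Let the Stieltjes series $S_0$ of $u_0$ be as in (2.1). We call $u$ a **rearrangement** of $u_0$ if its Stieltjes series is obtained from $S_0$ by a multiplier and has $\xi=0$.

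By Proposition 2.2, the rearrangements are listed as follows. For each $y$ choose a vertex of $[v^l_C,v^r_C]$, equal to the original $v(y)$ for all but finitely many $y$. The corresponding functional is computed by finitely many steps (2.3).

## 3. Difference operators

In terms of the Stieltjes series, equation (2) says that $\varphi^-S_0(x+1)-\varphi^+S_0(x)$ is a polynomial. So §2 applies to classical functionals.

**Theorem 3.1.** *A quasi-definite functional $u$ satisfies (1) for a nonscalar operator $L=\sum_{j=-r}^r\ell_jT^j$, after an affine change of $x$, if and only if after an affine change of $x$ it is a rearrangement of a classical functional.*

*Proof.* Whenever (2.1) holds, put $e=2$ if $\rho(\infty)=1$, and $e=1$ otherwise.

*Necessity.* Since $S\notin\mathbb C(x)$, relation (1.4) shows that $\ell_j\ne0$ if and only if $\ell_{-j}\ne0$. We may assume $\ell_{\pm r}\ne0$, and $r\ge1$ because $L$ is not scalar. After rescaling $x$, the indices $j$ with $\ell_j\neq0$ generate $\mathbb Z$.

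The integers $j$ with $S(x+j)\in\mathbb C(x)^\times S+\mathbb C(x)$ form a group, and by (1.4) it contains these indices. Hence (2.1) holds, and
$$\ell_j(x)=\rho(x)\rho(x+1)\cdots\rho(x+j-1)\,\ell_{-j}(x+j),\qquad j\ge1. \tag{3.1}$$

Let $d=\max_j\deg\ell_j$. We claim that $d\le er$. For $e=2$ this is (1.5). For $e=1$, let $f_j$ be the coefficient of $x^d$ in $\ell_j$, and put $f(t)=\sum f_jt^j$. By (1.5), $f$ vanishes to order at least $d$ at $t=1$. There are two cases.

- If $\rho(\infty)=z\ne0,\infty$, then (3.1) gives $f(t)=f(1/(zt))$. So $f$ also vanishes to order at least $d$ at $1/z\ne1$, and $2d\le2r$.
- If $\deg\rho\ne0$, then (3.1) shows that $f_j=0$ for all $j>0$ or for all $j<0$. Again $d\le r$.

The operator $L^k$ also satisfies (1). Its coefficients have degree at most $ekr$, and those of $T^{\pm kr}$ are nonzero. Relation (1.4) for $L^k$ with $j=kr$ is a polynomial multiple of (2.2). Therefore
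$$Ekr+\xi=\delta_{kr}\le ekr\quad\text{for large }k. \tag{3.2}$$

Let $S_0=O(x^{-1})$ be a minimal series obtained from $S$ by a multiplier. It satisfies $\varphi^-S_0(x+1)=\varphi^+S_0+U$ with $\max\deg\varphi^\pm=E$.

Suppose that $E<e$. Then $\varphi^\pm$ are either constants, or linear with equal leading coefficients. In both cases $U=O(x^{-1})$, so $U=0$.

- In the first case the leading terms give $\varphi^+=\varphi^-$, and $S_0$ is periodic.
- In the second case $S_0(x+1)/S_0(x)=(x-\alpha)/(x-\beta)$, and $\beta-\alpha$ is the degree of $S_0$, an integer. So $S_0$ is a rational function times a periodic series.

Periodic elements of $\mathcal L$ are constant, so both cases contradict $S_0\notin\mathbb C(x)$.

Thus $E\ge e$, and (3.2) gives $E=e$ and $\xi=0$. The first equality says that $S_0$ is the Stieltjes series of a classical functional. The second says that $u$ is a rearrangement of it.

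*Sufficiency.* A classical functional has $E\le\delta_1\le e$. Hence its rearrangement $u$ has $\delta_j\le ej$ for large $j$, and
$$M=\sum_{j\ge1}\max(\delta_j-ej,0)$$
is finite. Let $W$ be the space of operators $\sum_{|j|\le r}\ell_jT^j$ with $\deg\ell_j\le er$ that are symmetric for $u$. By (1.4), the coefficient $\ell_0$ is arbitrary, and for $j\ge1$ we may take
$$\ell_j=m_j\varphi_j^+,\qquad \ell_{-j}(x+j)=m_j(x)\varphi_j^-(x)$$
with any polynomial $m_j$ of degree at most $er-\delta_j$. So
$$\dim W\ge\sum_{j=0}^r(er-ej+1)-M=e\,\frac{r(r+1)}2+r+1-M. \tag{3.3}$$

For $L\in W$ expand $Lx^s=\sum_{k\le er}c_k(s)x^{s+k}$. Here $c_k$ is a polynomial of degree at most $er-k$. We impose the conditions $c_k=0$ for $k=er,er-1,\dots,1$ in turn.

If $e=1$, this amounts to at most $r(r+1)/2$ linear conditions.

If $e=2$, the equation $w(x+1)=\rho(x)w(x)$ has a formal solution $w=x^\gamma(1+O(x^{-1}))$, cf. [B, Proposition 1.1]. By (3.1), $L^*(wx^s)=wLx^s$. The coefficient of $x^{s+k}$ in $L^*x^s$ is $c_k(-s-k-1)$. So once all $c_i$ with $i>k$ vanish, we have
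$$c_k(s)=c_k(-s-\gamma-k-1).$$
Then $c_k=0$ amounts to at most $\lfloor(2r-k)/2\rfloor+1$ conditions. The total over $k$ is $r(r+1)$.

In both cases (3.3) shows that the elements of $W$ which do not raise degrees form a space of dimension at least $r+1-M$. For $r=M+1$ it contains a nonscalar operator, and Proposition 1.1 applies. ∎

**Corollary 3.2.** *Suppose that the roots of $\varphi^+\varphi^-$ in (2) are simple and no two of them differ by an integer. Then the rearrangements of $u_0$ are the functionals $\prod_{f\in F}(x-f)\,u_1$. Here $u_1$ is a classical functional obtained from $u_0$ by a multiplier that shifts these roots by integers. If $\alpha$ and $\beta$ run over the shifted roots of $\varphi^+$ and $\varphi^-$ respectively, then $F$ is any finite subset of*
$$\bigcup_\alpha\{\alpha,\alpha-1,\dots\}\ \cup\ \bigcup_\beta\{\beta+1,\beta+2,\dots\}.$$

*Proof.* On the class of a root the geodesic is one edge. We have $v^l\subset v^r$ for a root of $\varphi^+$, and $v^l\supset v^r$ for a root of $\varphi^-$. On all other classes the geodesic is a point.

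Given a rearrangement, take for $u_1$ the minimal functional whose jump lies far to the right in the first case and far to the left in the second. The rearrangement is obtained from $u_1$ by enlarging finitely many discs by one step, which is done by the first multiplier in (2.3). Conversely, these enlargements stay on the geodesics. ∎

**Remark 3.3.** These are functionals of the form found in [D1], [DI]. For the Meixner weight $(c)_xa^x/x!$ with a positive integer $c$, the two roots lie in one class and the geodesic has three vertices. Moving $v(y)$, $y\ge0$, from one end to the other deletes the mass at $y$. Examples of this kind were found in [D2].

The same count applies to $T_qp(x)=p(qx)$, where $q\ne0$ is not a root of unity. Call $u_0$ *$q$-classical* if
$$\varphi^-S_0(qx)=\varphi^+S_0(x)+U,\qquad\deg\varphi^\pm\le2,\quad\varphi^+(0)=\varphi^-(0),\quad U(0)=0, \tag{3.4}$$
with polynomials $\varphi^\pm\neq0$ and $U$. This gives the usual $q$-Pearson equation $\langle u_0,(\varphi^+(x)p(qx)-\varphi^-(x/q)p(x))/x\rangle=0$.

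**Theorem 3.4.** *Let (1) hold for $L=\sum_{j=-r}^r\ell_jT_q^j$, where the indices with $\ell_j\ne0$ generate $\mathbb Z$. Then $S=gS_0+h$, where $g,h\in\mathbb C(x)$ and $S_0$ is the Stieltjes series of a $q$-classical functional.*

*Proof.* Put $F_j=q^j\ell_{-j}(q^jx)S(q^jx)-\ell_j(x)S(x)$. Applying $L$ and (1.1) to $x^k$, we get
$$\sum_jq^{jk}\ell_j\in\operatorname{span}(1,x^{-1},\dots,x^{-k}),\qquad\sum_jq^{jk}F_j\in x^{-k}\mathbb C[x]. \tag{3.5}$$
So the $\ell_j$ are polynomials in $x^{-1}$ of degree at most $2r$, and $F_j\in x^{-2r}\mathbb C[x]$. As before, $S(qx)=\rho S+\sigma$, and we may assume $\ell_{\pm r}\ne0$.

Lemma 2.1 and the construction of multipliers by (2.3) carry over to the classes of $\mathbb C^\times/q^{\mathbb Z}$, with $y(1+\varepsilon)$ in place of $y+\varepsilon$. Thus elementary multipliers at nonzero points lead to a series $S_0$ with $\varphi^-S_0(qx)=\varphi^+S_0+U$. Here $\varphi^\pm,U$ are Laurent polynomials, and $\varphi^+\varphi^-$ has $D$ zeros in $\mathbb C^\times$. On the other hand, $\ell_r\ell_{-r}$ has at least $rD$ zeros there.

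The *width* of a pair of Laurent polynomials is the difference between the largest and the smallest exponent that occur in the pair. Twice the width of $(\varphi^+,\varphi^-)$ equals $D+|\deg\rho|+|\operatorname{ord}_0\rho|$. The same formula shows that the width of $(\ell_r,\ell_{-r})$ is at least $r$ times that of $(\varphi^+,\varphi^-)$. So the latter is at most 2.

Suppose it is at most 1. We may take $\varphi^\pm$ to be polynomials of degree at most 1. Replace $S_0$ by $x^kS_0$, with $k$ large, and drop the polynomial part. Then $U$ becomes a polynomial, and multiplying the equation by $x$ gives (3.4).

Suppose the width is 2. Then the coefficients $f_j$ of $x^{-2r}$ in $\ell_j$ are not all zero. By (3.5), $\sum_j f_jq^{jk}=0$ for $0\le k<2r$. This system has a one-dimensional space of solutions, and a nonzero solution has no zero entry. In fact $\sum f_jt^j$ is proportional to $t^{-r}\prod_{k=0}^{2r-1}(t-q^k)$, which gives $f_1=q^{1-2r}f_{-1}$.

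The coefficients of $x^{-2r}$ in $F_j$ solve the same system, and they vanish because $F_0=0$. The definition of $F_1$ now gives $\rho(0)=1$ and $\sigma(0)=0$. Our multipliers are regular and invertible at 0, so they preserve these two conditions. This gives (3.4). ∎

## 4. The recurrence relation as a difference system

We turn to differential operators. Call a functional $u$ *tame* if its Hankel determinants of all large orders are nonzero, and each $p_k(n)$ is a rational function of $n$ for large $n$. In this section $u$ is tame, $n$ is large, and
$$S'=\omega S+\sigma,\qquad\omega,\sigma\in\mathbb C(x). \tag{4.1}$$
By Proposition 1.2, this covers every solution of Krall's problem. Let $\varphi$ be the monic least common denominator of $\omega$ and $\sigma$. Put $V=\varphi\omega/2$ and $U=\varphi\sigma$. The polynomials $\varphi,V,U$ have no common zero.

We recall the deformation equations, which go back to Laguerre, cf. [M]. Let $Q_n=h_nx^{-n-1}+\cdots$ be $P_nS$ minus its polynomial part. Then
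$$Y_{n+1}=A_nY_n,\qquad Y_n=\begin{pmatrix}P_n&Q_n\\P_{n-1}&Q_{n-1}\end{pmatrix},\qquad A_n=\begin{pmatrix}x-b_n&-a_n\\1&0\end{pmatrix}, \tag{4.2}$$
where $a_n=h_n/h_{n-1}\neq0$. The numbers $a_n,b_n$ and each coefficient of $x^{n+1}Q_n/h_n$ are polynomials in finitely many $p_k(n+i)$. So they are rational in $n$.

We have $Y_n=Z_n\left(\begin{smallmatrix}1&S\\0&1\end{smallmatrix}\right)$ with a polynomial matrix $Z_n$. Its determinant is $h_{n-1}+O(x^{-1})$, and so equals $h_{n-1}$. In particular, $P_n$ and $P_{n-1}$ are coprime. Put
$$B_n=\Bigl(\varphi Y_n'+Y_n\begin{pmatrix}V&0\\0&-V\end{pmatrix}\Bigr)Y_n^{-1}=\Bigl(\varphi Z_n'+Z_n\begin{pmatrix}V&U\\0&-V\end{pmatrix}\Bigr)Z_n^{-1}. \tag{4.3}$$
The second expression shows that $B_n$ is a traceless polynomial matrix. The first shows that its degree in $x$ is bounded and its coefficients are rational in $n$. Writing out the compatibility condition $\varphi A_n'=B_{n+1}A_n-A_nB_n$, we find
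$$B_n=\begin{pmatrix}\Omega(n)&-a(n)\Theta(n)\\\Theta(n-1)&-\Omega(n)\end{pmatrix},$$
$$\Omega(n+1)+\Omega(n)=(x-b(n))\Theta(n),\qquad\Delta(n+1)-\Delta(n)=\varphi\,\Theta(n). \tag{4.4}$$
Here $\Delta(n)=-\det B_n=\Omega(n)^2-a(n)\Theta(n)\Theta(n-1)$. These are identities in $\mathbb C(n)[x]$. Also
$$\Theta(n)=\varphi\,(P_n'Q_n-P_nQ_n'+\omega P_nQ_n)/h_n.$$
Let $s=\deg\varphi$ and $m=\max(0,1+\deg\omega)$. The last formula gives
$$\deg_x\Theta=s+m-2. \tag{4.5}$$
The leading coefficient of $\Theta$ is a nonzero constant if $m\ge1$, and is $2n+\mathrm{const}$ if $m=0$.

Finally, measure the growth of the recurrence coefficients by
$$K=\max\bigl(0,\ \deg_nb,\ \tfrac12\deg_na\bigr).$$

**Theorem 4.1.** *We have $K\in\{0,\frac12,1\}$. There is a polynomial $\pi$ of degree $2-2K$, dividing $\varphi$, with the following properties.*

*(i) The function $\pi\omega$ is regular at the roots of $\pi$.*

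*(ii) If $K>0$, then every root of $\varphi$ is a root of $\pi$, and $\pi\omega$ is a polynomial of degree 1.*

*(iii) If $K=0$, then $B_n/\varphi=nG(x)+O(1)$ as $n\to\infty$, where $G^2=\pi^{-1}I$.*

The proof uses three lemmas.

**Lemma 4.2.** *If $K>0$, then $1\le m\le1/K$.*

*Proof.* Expand the elements of $\mathbb C(n)[x]$ at $n=\infty$. Give $n$ weight 1 and $x$ weight $K$, and denote the part of top weight by a bar. Let $\alpha n^{2K}$ and $\beta n^K$ be the terms of these degrees in $a$ and $b$. They are not both zero. By (4.4),
$$\bar\Delta=\tfrac14\bar\Theta^2H,\qquad H=(x-\beta n^K)^2-4\alpha n^{2K}.$$
Since $H$ is not a monomial, neither is $\bar\Delta$, and so $\partial_n\bar\Delta\ne0$. The second equation in (4.4) gives
$$\partial_n\bar\Delta=x^s\bar\Theta. \tag{4.6}$$
Hence $\Theta$ has weight $(s-2)K+1$. By (4.5) its weight is at least $(s+m-2)K$, so $mK\le1$.

Suppose that $m=0$. Let $x^j$ and $x^i$ be the lowest powers of $x$ in $\bar\Theta$ and $H$. Then $j\le s-2$ and $i\le1$, so both come with positive powers of $n$. The lowest power of $x$ in $\partial_n\bar\Delta$ is therefore $x^{2j+i}$. Now (4.6) gives $j=s-i\ge s-1$, a contradiction. ∎

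Since $2K$ is an integer, $K\in\{0,\frac12,1\}$. From now on, expansions are in $n$ with $x$ fixed. Define $d$ and $\pi\ne0$ by
$$\Pi(n,x):=\bigl(x-b(n-\tfrac12)\bigr)^2-4a(n)=\pi(x)n^d+O(n^{d-1}).$$
If $K=0$, then $d=0$ and $\deg\pi=2$. If $K=\frac12$, then $d=1$ and $\pi$ is constant. If $K=1$, then either $d=2$, or else $d=1$, $\deg_n a=2$ and $\deg\pi=1$.

**Lemma 4.3.** *We have $d\le1$ and*
$$\Theta=\frac{4\varphi}{(2-d)\pi}\,n^{1-d}+O(n^{-d}). \tag{4.7}$$
*Let $c$ be a root of $\varphi$. Then $\Theta(n,c)\not\equiv0$, and the following hold.*

*(a) If $K>0$, then $\pi(c)=0$.*

*(b) If $\operatorname{ord}_c\varphi>\operatorname{ord}_c\pi\ge1$, then $V(c)=0$.*

*Proof.* Let $\Theta$ have degree $\delta$ in $n$. By (4.4), $\Omega=O(n^{\delta+K})$ and
$$2\Omega(n)=\bigl(x-b(n-\tfrac12)\bigr)\Theta(n-\tfrac12)+O(n^{\delta+K-2}).$$
Also $\Theta(n)\Theta(n-1)=\Theta(n-\frac12)^2+O(n^{2\delta-2})$. Since $2K-2\le d-1$ in all cases, we get
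$$\Delta(n)=\tfrac14\Theta(n-\tfrac12)^2\,\Pi(n,x)+O(n^{2\delta+d-1}). \tag{4.8}$$
The same computation is valid for a numerical value $x=c$, with $\delta$ replaced by the degree of $\Theta(n,c)$.

First let $x$ be an indeterminate, and write $\Theta=\theta(x)n^\delta+\cdots$. The leading coefficient of $\Theta$ in $x$ shows that $\delta\ge0$. By (4.8), $\Delta=\frac14\theta^2\pi n^{2\delta+d}+\cdots$. The case $\delta=d=0$ contradicts the second equation in (4.4). So $2\delta+d>0$, and that equation gives
$$\delta+d=1,\qquad(2\delta+d)\,\theta\pi=4\varphi.$$
This proves $d\le1$ and (4.7).

Now let $\varphi(c)=0$. By (4.3), $B_n(c)$ is conjugate to the nonzero matrix $\left(\begin{smallmatrix}V(c)&U(c)\\0&-V(c)\end{smallmatrix}\right)$. Hence $\Delta(n,c)=V(c)^2$ does not depend on $n$. If $\Theta(n,c)$ vanished identically, then so would $\Omega(n,c)$ by (4.4), and $B_n(c)$ would be zero. So $\Theta(n,c)$ has a degree $\delta'$.

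If $K>0$ and $\pi(c)\ne0$, then $d=1$. By (4.8), $\Delta(n,c)$ has the odd degree $2\delta'+1$, which is impossible for a constant. This proves (a).

Under the assumption of (b), we have $\delta'\le-d$ by (4.7), and $\Pi(n,c)=O(n^{d-1})$. Then (4.8) gives $V(c)^2=O(n^{-d-1})$, so $V(c)=0$. ∎

**Lemma 4.4.** *If $\varphi(c)=0$, then $\kappa(n)=P_{n+1}(c)/P_n(c)$ is a nonzero rational function of $n$, and $\tilde u=(x-c)u$ is tame. Its data are*
$$\tilde a(n)=\frac{a(n)\kappa(n)}{\kappa(n-1)},\qquad\tilde b(n)=b(n+1)+\kappa(n+1)-\kappa(n),$$
$$\tilde\omega=\omega+\frac1{x-c},\qquad\tilde\sigma=(x-c)\sigma+\langle u,1\rangle\,\tilde\omega.$$

*Proof.* By (4.3), the vector $(P_{n+1}(c),P_n(c))^t$ is an eigenvector of $B_{n+1}(c)$ with eigenvalue $V(c)$. Thus
$$\Theta(n,c)P_{n+1}(c)=\bigl(\Omega(n+1,c)+V(c)\bigr)P_n(c).$$
Now $\Theta(n,c)\not\equiv0$, and consecutive polynomials are coprime. Hence $P_n(c)\ne0$ for large $n$, and $\kappa$ is rational and nonzero.

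Suppose that $\deg p<n$ and $p$ is $\tilde u$-orthogonal to all polynomials of degree less than $n$. Then $(x-c)p$ is a multiple of $P_n$, so $p=0$. Thus the large Hankel determinants of $\tilde u$ are nonzero. Its orthogonal polynomials and their norms are
$$\tilde P_n=\frac{P_{n+1}-\kappa(n)P_n}{x-c},\qquad\tilde h_n=-\kappa(n)h_n.$$
This gives tameness and the formulas for $\tilde a,\tilde b$. The other two follow from $\tilde S=(x-c)S-\langle u,1\rangle$. ∎

**Remark 4.5.** This is Christoffel's transformation. It acts on (4.2) by $\tilde A_n=R_{n+1}A_nR_n^{-1}$, where
$$R_n=\begin{pmatrix}x-b(n)-\kappa(n)&-a(n)\\1&-\kappa(n-1)\end{pmatrix}.$$
The lemma says that at a root of $\varphi$ this multiplier is rational in $n$, as in [B].

*Proof of Theorem 4.1.* Lemma 4.3 gives $\deg\pi=2-2K$ and $\pi\mid\varphi$. If $K=0$, then (4.7) and (4.8) give $B_n=O(n)$ and $\Delta=n^2\varphi^2/\pi+O(n)$. Since $B_n^2=\Delta I$, this proves (iii).

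To prove (i), suppose that $\omega$ has a pole of order $k>\operatorname{ord}_c\pi\ge1$ at $c$. Apply Lemma 4.4. The function $\tilde\omega$ again has a pole of order $k$ at $c$. We check that $\tilde\pi$ is proportional to $\pi$.

- If $K=0$, the relation $\kappa(n)+a(n)/\kappa(n-1)=c-b(n)$ shows that $\kappa$ is bounded. So $\tilde a,\tilde b$ have the same limits as $a,b$, and $\tilde\pi=\pi$.
- If $K=1$, then $\deg_n\tilde a=2$, so $\tilde K=1$. The linear polynomial $\tilde\pi$ vanishes at $c$ by Lemma 4.3(a).

As long as the order of the pole of $\sigma$ at $c$ exceeds $k$, the transformation lowers it. After finitely many steps we have $\operatorname{ord}_c\varphi=k$ and $V(c)\ne0$. This contradicts Lemma 4.3(b).

Finally, let $K>0$. By Lemma 4.3(a) and (i), $\pi\omega$ is a polynomial. If $K=1$, then $m=1$ by Lemma 4.2. If $K=\frac12$, then $\varphi=1$, and Lemma 4.2 together with (4.5) gives $m=2$. In both cases $\deg(\pi\omega)=1$. ∎

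## 5. Differential operators

**Theorem 5.1.** *A quasi-definite functional $u$ satisfies (1) for a differential operator of positive order if and only if it belongs to one of the families* (H), (B), (L), (J), *up to a constant factor and an affine change of $x$.*

*Proof of necessity.* By Proposition 1.2, the results of §4 apply. We first show that
$$\text{every root of }\varphi\text{ is a root of }\pi,\qquad\pi\omega\in\mathbb C[x],\qquad\deg(\pi\omega)\le1. \tag{5.1}$$
For $K>0$ this is Theorem 4.1(ii).

Let $K=0$. The vector $\mathbf p=(P_n,P_{n-1})^t$ satisfies $\varphi\mathbf p'=(B_n-V)\mathbf p$. By Theorem 4.1(iii),
$$\mathbf p^{(j)}=\bigl(n^jG^j+O(n^{j-1})\bigr)\mathbf p,$$
where the matrix is rational in $n$ and $x$. Since $N$ is even, $0=(L-\lambda_n)P_n=\eta_1P_n+\eta_2P_{n-1}$ with $\eta_1,\eta_2\in\mathbb C(n,x)$ and
$$\eta_1=\ell_N\pi^{-N/2}n^N-\lambda_n+O(n^{N-1}).$$
The polynomials $P_n,P_{n-1}$ are coprime and their degrees grow, so $\eta_1=\eta_2=0$. Therefore $\ell_N$ is a constant multiple of $\pi^{N/2}$, and has degree $N$. (For measures of Nevai class this is the result of [BRS].) Now (1.2) gives $\varphi\mid\ell_N$ and $\omega=O(x^{-1})$. Together with Theorem 4.1(i), this proves (5.1).

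We next need a local fact.

**Lemma 5.2.** *Let $c\in\mathbb C$, and let $y\in\mathbb C((x-c))$ satisfy $y'=\omega y+t\sigma$ with $t\in\{0,1\}$. Then $y$ has no pole.*

*Proof.* Using (4.1), write $\mathcal D_jS=g_jS+k_j$ with rational $g_j,k_j$. By (1.3), $g_j=0$ and $k_j$ is a polynomial. The same computation gives $\mathcal D_jy=tk_j$. So $L^*(yp)-yLp$ is a polynomial for all $p$, and $L$ is symmetric for the functional $\nu(p)=\operatorname{Res}_c(py)$.

Suppose that $y$ has a pole of order $k\ge1$. The radical of the form $\nu(fp)$ is the ideal generated by $(x-c)^k$, and by symmetry it is $L$-invariant. So $L$ acts on the finite-dimensional quotient. Infinitely many $P_n$ have nonzero images there, since consecutive ones are coprime. These images are eigenvectors with infinitely many different eigenvalues, a contradiction. ∎

We return to the proof of necessity. Take $k$ large and put $u_*=\pi^ku\ne0$. By (4.1) and (5.1),
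$$\langle u_*,\pi p'+\tau_*p\rangle=0\quad\text{for all }p,\qquad\tau_*=\pi\omega+(k+1)\pi'. \tag{5.2}$$
For $p=x^j$ this expresses the moment of order $j+1$ through lower ones. Its coefficient is nonzero: for $\deg\pi=2$ because $k$ is large, and otherwise by Theorem 4.1(ii). Thus (5.2) determines $u_*$ up to a factor.

If $\pi$ is constant, (5.2) is the equation of the Hermite functional after an affine change.

Let $\pi$ have a double root. We may assume $\pi=x^2$ and $\omega=\alpha/x+\gamma/x^2$. If $\gamma=0$, then (5.2) gives $xu_*=0$, which is impossible. So $\gamma\ne0$, and $\partial-\omega$ is bijective on $\mathbb C((x))$. By Lemma 5.2, $\sigma=y'-\omega y$ with $y$ regular, so $\varphi=x^2$. Then (5.2) holds with $k=0$, and after rescaling $x$ we are in case (B).

In the remaining cases the roots of $\pi$ are simple. After an affine change, $\omega=w'/w$ with $w=x^\alpha e^{-x}$ or $w=(1-x)^\alpha(1+x)^\beta$. Let $\alpha_c$ be the exponent of $w$ at a root $c$ of $\pi$.

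By Lemma 5.2 with $t=0$, no $\alpha_c$ is a negative integer. So the functional $u_0=u^\alpha$ or $u^{\alpha,\beta}$ is defined. The functional $\pi^ku_0$ is a nonzero solution of (5.2). Hence, up to a factor,
$$u=u_0+\sum_c\nu_c.$$

Suppose that $\alpha_c\notin\mathbb Z$. Then $\partial-\omega$ is bijective on $\mathbb C((x-c))$, and Lemma 5.2 shows that $\sigma$ has at most a simple pole at $c$. The contribution of $u_0$ to $\sigma=S'-\omega S$ also has at most simple poles. If $\nu_c\ne0$, its Stieltjes series has a pole of some order $j\ge1$ at $c$. It then contributes a pole of order $j+1$, since $j+\alpha_c\ne0$. Therefore $\nu_c=0$, and we are in case (L) or (J). ∎

*Proof of sufficiency.* Suppose that $\langle u_0,\pi p'+\tau p\rangle=0$ for all $p$, with $\deg\pi\le2$ and $\deg\tau\le1$. Then $\Lambda=\pi\partial^2+\tau\partial$ is symmetric for $u_0$ and does not raise degrees. This settles (H) and (B).

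In cases (L) and (J) take $\pi=x$ or $\pi=1-x^2$, and $\tau=(\pi w)'/w$. Write $u=u_0+\sum_{c\in\mathcal E}\nu_c$, where $\mathcal E$ is the set of endpoints with $\alpha_c\in\mathbb Z_{\ge0}$.

**Lemma 5.3.** *For $c\in\mathcal E$ there is a differential operator $\Gamma_c$ with polynomial coefficients that does not raise degrees and satisfies*
$$\langle u_0,f\,\Gamma_cp+p\,\Gamma_cf\rangle=f(c)p(c).$$

*Proof.* In case (J) we may assume $c=1$, and we first take $\operatorname{Re}\beta$ large. For $\alpha=0$, integration by parts shows that we can take
$$\Gamma=\tfrac12-\partial\quad\text{in case (L)},\qquad\Gamma=2^{-\beta-1}\bigl((1+x)\partial+\tfrac{\beta+1}2\bigr)\quad\text{in case (J)}.$$
Suppose that $\Gamma$ works for $w$, and put $\mathcal A=\pi\partial+\tau$. Then $\int\pi w\,fp'=-\int w\,(\mathcal Af)\,p$. Also $(\mathcal Af)(c)=\tau(c)f(c)$, where $\tau(c)=(\alpha+1)\pi'(c)\ne0$. So $-\tau(c)^{-2}\,\partial\,\Gamma\mathcal A$ works for $\pi w$.

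Induction gives $\Gamma_c$ for all $\alpha\in\mathbb Z_{\ge0}$. Its coefficients are entire in $\beta$, so the identity extends to all admissible $\beta$. ∎

Put $e_{c,i}(p)=(\Lambda^ip)(c)$. We have
$$\Lambda(x-c)^j=j(j+\alpha_c)\pi'(c)(x-c)^{j-1}+O((x-c)^j).$$
Hence $e_{c,0},\dots,e_{c,i-1}$ form a basis of the functionals annihilated by $(x-c)^i$.

For an operator $X$ and a functional $\mu$, consider the skew form $[X]_\mu(f,p)=\langle\mu,fXp-pXf\rangle$. By Lemma 5.3,
$$[\Lambda^j]_{u_0}=0,\qquad[\Lambda^i\Gamma_c\Lambda^j-\Lambda^j\Gamma_c\Lambda^i]_{u_0}=e_{c,i}\wedge e_{c,j}. \tag{5.3}$$

Fix $k\ge1$ such that $(x-c)^k\nu_c=0$ for all $c\in\mathcal E$. For large $M$, let $W_M$ be spanned by the powers $\Lambda^j$ with $0\le j\le M$, and by the second operators in (5.3) with $c\in\mathcal E$ and $0\le i<k\le j\le M$. These operators do not raise degrees. By (5.3) they are linearly independent, so
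$$\dim W_M=(1+k|\mathcal E|)M+O(1).$$

Let $N_0$ bound the orders of the $\Gamma_c$. The operator $\Lambda$ lowers the order of vanishing at an endpoint by at most 1. So any $X\in W_M$ lowers it by at most $M+k+N_0$. It follows that $[X]_{\nu_c}$, and hence $[X]_u$, lies in the span of the forms
$$e_{c,i}\wedge e_{c,j},\qquad c\in\mathcal E,\quad i<k,\quad j<M+2k+N_0.$$
This span has dimension at most $k|\mathcal E|M+O(1)$. The kernel of $X\mapsto[X]_u$ on $W_M$ therefore has dimension at least $M-O(1)$. For large $M$ it contains a nonscalar operator, and Proposition 1.1 completes the proof of Theorem 5.1. ∎

**Corollary 5.4 (Magnus's conjecture).** *Let $\mu$ be a positive measure on $\mathbb R$ with infinite support and finite moments. Its orthogonal polynomials are eigenfunctions of a differential operator of positive order if and only if, up to a positive factor and a real affine change of $x$, it is one of*
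$$e^{-x^2}dx,\qquad x^\alpha e^{-x}\mathbf 1_{x>0}\,dx+M_0\delta_0,\qquad(1-x)^\alpha(1+x)^\beta\mathbf 1_{|x|<1}\,dx+M_1\delta_1+M_{-1}\delta_{-1}.$$
*Here $\alpha,\beta>-1$ and $M_c\ge0$, and $M_c=0$ unless the exponent at $c$ is an integer.*

*Proof.* Sufficiency follows from Theorem 5.1. For necessity, note that $\pi$ is real, since $a_n$ and $b_n$ are real. For large even $k$, the measure $\pi^k\mu$ is positive and satisfies the Pearson equation (5.2).

A positive definite solution of such an equation is, after a real affine change, given by a multiple of the Hermite, Laguerre or Jacobi weight, and the roots of $\pi$ are the finite endpoints [KLS, Chapter 4]. These measures are determined by their moments. So $\mu$ has a classical density away from the endpoints, and its exponents exceed $-1$ because $\mu$ is finite. What remains of $\mu$ consists of masses at the endpoints. The condition on these masses was obtained in the proof of Theorem 5.1. ∎
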